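\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\dd}{\,\mathrm d}

\title{Commutants of polynomials in free variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a von Neumann algebra version of Bergman's centralizer theorem. Let
$X_1,\dots,X_n$ have finite free Fisher information, or let them be free with
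non-atomic distributions. We show that every nonconstant, non-composite
self-adjoint polynomial in these variables (involving at least two of them in
the second case) generates a maximal abelian and maximal amenable subalgebra.
We also show that two such polynomials are unitarily equivalent exactly when a
nonzero polynomial intertwines them. The proofs rest on the Lebesgue
decomposition of the joint distribution of one polynomial acting on the left
and another acting on the right.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{BBGS}, Belinschi, Bercovici, Gu and Skoufranis read off the
two-variable Cauchy transform of a bi-free convolution from the resolvent of an
upper triangular $2\times2$ matrix, and used it to locate the atoms of the
convolution. Their method also computes the joint distribution of a polynomial
$p$ in the left variables and a polynomial $q$ in the right variables
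\cite[Proposition 3.11]{BBGS}. They point out that bi-free distributions, unlike
free convolutions, can be singular without having atoms. In the basic example
of bi-freeness, where free variables act on $L^2(M)$ by left and by right
multiplication, the singular parts carry structural information about the von
Neumann algebra $M$. Indeed, if $p\zeta=\zeta q$, then the joint distribution of
$p$ and $q$ in the vector $\zeta$ lives on the diagonal. To describe the
singular parts for all vectors is therefore to find, in particular, every
operator that commutes with a given polynomial.

The purpose of this article is to give that description. In the free algebra,
Bergman's theorem \cite{Ber} says that the centralizer of a non-composite
polynomial $p$ is $\C[p]$. We show that passing to the weak closure creates
nothing new. Suppose, for instance, that $M=L(\mathbb F_n)$ is generated by free
semicircular variables. Write a nonconstant self-adjoint polynomial as
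$P=\varphi(p)$, with $\varphi\in\R[t]$ and $p=p^*$ not composite. Then
\[
\{P\}'\cap M=W^*(p),
\]
and $L^2(M)\ominus L^2(W^*(p))$ is an infinite multiple of the coarse
$W^*(p)$-bimodule. Two of these maximal abelian subalgebras are either mutually
coarse or conjugate by the polar part of a polynomial. Two self-adjoint
polynomials are unitarily equivalent in $M$ if and only if they have the same
eigenvalues on all tuples of matrices (see Theorem \ref{Main} and its
corollaries). Moreover, $W^*(p)$ is maximal amenable, and it contains every
amenable subalgebra that meets it in a diffuse algebra (Theorem \ref{Absorb}).
All of this holds for every tuple of finite free Fisher information, with no
freeness assumption. It also holds for non-atomic variables $X_j\in M_j$ in any
tracial free product $M_1*\cdots*M_n$, for polynomials that involve at least two
variables.

To our knowledge, such statements were available only for particular
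polynomials of degree one or two. Popa \cite{Popa} proved that a generator of a
free group gives a maximal amenable subalgebra. The radial subalgebra, generated
by $\sum_j(g_j+g_j^{-1})$, is maximal abelian by Pytlik \cite{Pyt}. Its bimodule
was determined by R\u adulescu \cite{Rad} and by Dykema and Mukherjee \cite{DM}.
It is maximal amenable by Cameron, Fang, Ravichandran and White \cite{CFRW}, and
absorption was proved for the generator by Houdayer \cite{Hou} and for the radial
subalgebra by Wen \cite{Wen}. Other cases include the cup subalgebra \cite{Br}, a
sum in a free product of hyperfinite factors \cite{Shi}, the $q$-Gaussian
generators \cite{PSW}, and the weighted sums of semicircular elements of
Boutonnet and Popa \cite{BP}. The irreducibility theorems of Fig\`a-Talamanca and
Steger \cite{FTS} for anisotropic random walks are close in spirit. The solution
of the Peterson--Thom conjecture \cite{Hay,BC} shows that maximal amenable
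subalgebras of $L(\mathbb F_n)$ are absorbing, but it does not decide whether a
given subalgebra is maximal amenable.

For a general polynomial there is no basis with which to compute. Instead we
apply a derivation to a product of two resolvents, as Voiculescu did for one
resolvent in his approach to subordination \cite{V2000}. Poltoratski's theorem
on ratios of Cauchy transforms turns the resulting identity, at almost every
singular point, into an identity in the free algebra. There Vol\v ci\v c's free
Bertini theorem \cite{Vol} applies.

Section \ref{back} collects the background. In Section \ref{sec:fibres} we
disintegrate the free algebra over the spectrum of one polynomial. Section
\ref{sec:leftright} contains the Lebesgue decomposition and its consequences for
commutants, unitary equivalence and bi-free distributions. The last section,
Section \ref{sec:absorb}, deals with maximal amenability.

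\section{Notations and background}\label{back}

\subsection{Noncommutative random variables and polynomials}
Throughout, $M$ is a von Neumann algebra with separable predual, $\tau$ is a
faithful normal tracial state on $M$, and $X_1,\dots,X_n\in M$ are self-adjoint,
with $n\ge2$. We write $\partial_j$ for the free difference quotient, the
derivation determined by $\partial_jX_i=\delta_{ij}1\otimes1$. We always assume
one of the following two hypotheses.
\begin{enumerate}
\item[(F)] $M=W^*(X_1,\dots,X_n)$, and the free Fisher information \cite{V5} is
finite. That is, there are $\xi_j=\xi_j^*\in L^2(M)$ such that
$(\tau\otimes\tau)(\partial_jm)=\tau(\xi_jm)$ for all polynomials $m$.
\item[(P)] $M=M_1*\cdots*M_n$ is a tracial free product, and each $X_j$ belongs
to $M_j$ and has a non-atomic distribution.
\end{enumerate}
For example, (F) holds for free semicircular families, for their sums with an
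arbitrary tuple free from them \cite{V5}, and for $q$-Gaussian families with
$-1<q<1$ \cite{MS}.

Under either hypothesis a nonzero polynomial in $X_1,\dots,X_n$ has trivial
kernel; see \cite[Theorem 3.1]{MSW} or \cite{CS} for (F), and \cite{SS} for (P).
We may thus identify the unital algebra $\cP$ generated by the $X_j$ with the free
algebra. Nonconstant self-adjoint elements of $\cP$ have non-atomic
distributions, and nonzero elements are invertible in the algebra $\cU$ of
operators affiliated with $M$. We denote by $\cP_d$ the space of polynomials of
degree at most $d$. The \emph{leading part} of a polynomial is its homogeneous
component of highest degree.

A nonconstant polynomial is \emph{irreducible} if it is not a product of two
nonconstant ones. It is \emph{composite} if it equals $\varphi(h)$ with $h\in\cP$,
$\varphi\in\C[t]$ and $\deg\varphi\ge2$. We use the following facts, in which $Z$
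denotes an $n$-tuple of complex square matrices of a common size.
\begin{enumerate}
\item[(A1)] The centralizer in $\cP$ of a nonconstant polynomial is of the form
$\C[h]$ \cite[Theorem 5.3]{Ber}.
\item[(A2)] If $h$ is nonconstant and not composite, then $h-\lambda$ is
irreducible for all but finitely many $\lambda\in\C$ \cite[Theorem 3.2]{Vol}.
\item[(A3)] Given $f,g\in\cP$, the matrices $f(Z)$ and $g(Z)$ have the same
eigenvalues for all $Z$ if and only if $fa=ag$ for some nonzero $a\in\cP$
\cite[Corollary 4.4]{Vol}.
\item[(A4)] If two principal right ideals of $\cP$ have nonzero intersection,
then their sum is principal. The same holds for left ideals
\cite[Theorem 2.3.7 and Corollary 2.5.2]{Cohn}.
\item[(A5)] If $0\ne h\in\cP$, then for every sufficiently large $N$ there is a
tuple $Z$ of size $N$ with $h(Z)$ invertible. This is Amitsur's theorem on generic
matrices \cite[Section 3.2]{Row}.
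\end{enumerate}

We call $P\in\cP$ \emph{admissible} if it is self-adjoint and nonconstant and,
under (P), does not belong to any $\C[X_j]$. An admissible polynomial that is not
composite is called \emph{primitive}. Every admissible $P$ equals $\varphi(p)$
for some primitive $p$ and some $\varphi\in\R[t]$. Indeed, the centralizer $\C[h]$
of $P$ is stable under the involution, so $h^*$ is an affine function of $h$.
Either the real or the imaginary part of $h$ then generates $\C[h]$; call it $p$.
If $p=\psi(h_1)$, then $h_1$ commutes with $P$, so $h_1\in\C[p]$ and $\deg\psi=1$.

\subsection{Derivations and conjugate variables}
We treat the two hypotheses together. Under (F) we put $\cS=\cP$,
$\nabla_j=\partial_j$ and $\epsilon=0$. Under (P) we choose weakly dense unital
$*$-subalgebras $\cS_j\subseteq M_j$ of countable dimension with $X_j\in\cS_j$, and
let $\cS\subseteq M$ be their algebraic free product. In this case we put
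$\xi_j=0$ and $\epsilon=1$, and $\nabla_j\colon\cS\to\cS\otimes\cS$ is the
liberation derivation of \cite{V6}:
\[
\nabla_jm=\delta_{ij}(m\otimes1-1\otimes m),\qquad m\in\cS_i.
\]
We usually suppress $j$ and write $\nabla m=\sum m'\otimes m''$ for a fixed finite
representation. If $m\in\cP_d$, all the $m'$ and $m''$ are taken in $\cP_d$.

For $m,a,b\in\cS$ define
\begin{equation}\label{explicit}
\begin{gathered}
L(a,m)=\sum\tau(am')m'',\qquad R(m,b)=\sum m'\tau(m''b),\\
T(m;a,b)=\sum\tau(am')\tau(m''b),
\end{gathered}
\end{equation}
and let $L(m)=L(1,m)$, $R(m)=R(m,1)$. Under (P), $-L$ and $R$ are the orthogonal
projections onto the spans of the reduced words that begin, respectively end,
with a letter from $\cS_j$. Hence in both cases
\begin{equation}\label{SD}
(\tau\otimes\tau)(\nabla m)=\tau(\xi m),\qquad m\in\cS.
\end{equation}
Moreover, $\|L(m)\|_2$ and $\|R(m)\|_2$ are bounded by a constant times $\|m\|$.
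Under (F) this is Dabrowski's inequality, with constant $2\|\xi\|_2$
\cite[Lemma 12]{Dab}. The Leibniz rule gives
\begin{equation}\label{LR}
L(a,m)=L(am)-L(a)m,\qquad R(m,b)=R(mb)-mR(b).
\end{equation}
Applying \eqref{SD} to $amb$, we also find that
\begin{equation}\label{Gamma}
T(m;a,b)=\tau(m\Gamma(b,a)),\quad\text{where}\quad
\Gamma(b,a)=b\xi a-bL(a)-R(b)a .
\end{equation}

In particular, $\tau(aR(m))=\tau(m\Gamma(1,a))$ and
$\tau(L(m)b)=\tau(m\Gamma(b,1))$ are normal functionals of $m$. By Kaplansky's
theorem, $L$ and $R$ extend to bounded maps $M\to L^2(M)$ which are
weak$^*$-to-weak continuous on bounded sets. We use \eqref{LR} and \eqref{Gamma}
to define $L(a,m)$, $R(m,b)$, $\Gamma(b,a)$ and $T(m;a,b)$ for all $m,a,b\in M$,
and $T(m;a,b)$ also for $m\in L^2(M)$. These maps have the same continuity in each
variable separately. Multilinear identities therefore pass from $\cS$ to $M$, one
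variable at a time. We record the outcome.

\begin{lemma}\label{calculus}
Let $m,m_1,m_2,a,b\in M$.
\begin{enumerate}
\item $T(m;a,b)=\tau(m\Gamma(b,a))=\tau(L(a,m)b)=\tau(aR(m,b))$. If $m\in\cS$,
then \eqref{explicit} remains valid.
\item There is a constant $c_0$ such that $|T(m;a,b)|$ is at most $c_0$ times the
$2$-norm of any one argument times the operator norms of the other two.
\item $T(m_1m_2;a,b)=T(m_1;a,m_2b)+T(m_2;am_1,b)$.
\item $R(m,b)^*=(-1)^\epsilon L(b^*,m^*)$ and
$\Gamma(b,a)^*=(-1)^\epsilon\Gamma(a^*,b^*)$.
\item If $\zeta\in L^2(M)$ and $(a_k)$ is a bounded, weakly null sequence in $M$,
then $\sup_{\|b\|\le1}|T(\zeta;a_k,b)|\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Items (1), (3) and (4) hold on $\cS$, the last because
$\nabla(m^*)=(-1)^\epsilon\sum m''^*\otimes m'^*$. Item (2) follows from (1).
Item (5) is clear from \eqref{explicit} when $\zeta\in\cS$, and follows in general
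by approximation in $L^2(M)$.
\end{proof}

The next identity is needed only in Section \ref{sec:absorb}. Under (F), it is a
version of the computations in \cite{Dab,Dab2} that does not require $\xi$ to be
differentiable.

\begin{lemma}\label{Bochner}
For $a,b,a_1,b_1\in M$ we have
\begin{align*}
\tau(\Gamma(b,a)\Gamma(b_1,a_1))={}&T(\xi;a_1b,ab_1)\\
&+\tau(L(a,b_1)L(a_1,b))+\tau(R(a,b_1)R(a_1,b))\\
&+\epsilon\left[\tau(a_1b)\tau(L(a)b_1)-\tau(ab_1)\tau(a_1R(b))\right].
\end{align*}
\end{lemma}

\begin{proof}
It suffices to consider elements of $\cS$. We have
\[
(\nabla\otimes\id)\nabla m-(\id\otimes\nabla)\nabla m
=\epsilon\sum m'\otimes1\otimes m'',
\]
since both sides are derivations and they agree on generators. Consequently,
\[
\nabla R(b)=\sum b'\otimes R(b'')+\epsilon R(b)\otimes1,\qquad
\nabla L(a)=\sum L(a')\otimes a''-\epsilon1\otimes L(a).
\]
Define $\Gamma_0$ like $\Gamma$, with an element $\xi_0\in\cS$ in place of $\xi$.
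The Leibniz rule gives
\begin{align*}
\nabla\Gamma_0(b,a)={}&b(\nabla\xi_0)a+\sum b'\otimes\Gamma_0(b'',a)
+\sum\Gamma_0(b,a')\otimes a''\\
&+\epsilon[b\otimes L(a)-R(b)\otimes a].
\end{align*}
Apply $\tau(a_1\,\cdot)\otimes\tau(\cdot\,b_1)$. The left side becomes
$\tau(\Gamma_0(b,a)\Gamma(b_1,a_1))$, and the first three terms on the right become
\[
T(\xi_0;a_1b,ab_1)+\tau(b_1\Gamma_0(L(a_1,b),a))+\tau(a_1\Gamma_0(b,R(a,b_1))).
\]
Now let $\xi_0\to\xi$ in $L^2(M)$ and use Lemma \ref{calculus}(1).
\end{proof}

For a right $\cP$-module $W$, define a map on the algebraic tensor product
$W\otimes_\C\cU$ by
\[
\kappa_j(w\otimes t)=wX_j\otimes t-w\otimes X_jt.
\]
Under (P) we have $\nabla_j=\kappa_j\partial_j$ on $\cP$, and the following
observation lets us return from $\nabla_j$ to $\partial_j$.

\begin{lemma}\label{kappa}
The map $\kappa_j$ is injective.
\end{lemma}

\begin{proof}
Suppose that $\sum_iw_i\otimes t_i\neq0$ is in the kernel, with the $w_i$ linearly
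independent. Applying functionals dual to the $w_i$ shows that the span of the
$t_i$ is invariant under left multiplication by $X_j$. Thus $(X_j-\lambda)t=0$ for
some $\lambda\in\C$ and $0\ne t\in\cU$. But $X_j-\lambda$ is invertible in $\cU$.
\end{proof}

\subsection{Analytic transforms}\label{at}
Let $p\in\cP$ be self-adjoint, with distribution $\mu_p$. Put $A_p=W^*(p)$, and let
$E_p$ be the trace-preserving conditional expectation onto $A_p$. For
$\gamma\in L^2(M)$ we view $E_p(\gamma)$ as a function $x\mapsto\delta^p_x(\gamma)$
in $L^2(\mu_p)$, and set
\[
G^p_\gamma(z)=\tau\left((z-p)^{-1}\gamma\right)
=\int_\R\frac{\delta^p_x(\gamma)}{z-x}\dd\mu_p(x),\qquad z\in\C\setminus\R.
\]
As $\cS$ has countable dimension, we may choose representatives so that, for
$\mu_p$-almost every $x$, the map $\delta_x^p$ is a state on $\cS$ which vanishes
on $(p-x)\cS+\cS(p-x)$. Countable unions of null sets will be discarded without
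comment.

Let $\sigma$ be a finite positive measure on $\R$, let $f\in L^1(\sigma)$, and put
$G_{f\sigma}(z)=\int(z-t)^{-1}f(t)\dd\sigma(t)$. For Lebesgue-almost every $x$, the
limits $G_{f\sigma}(x\pm i0)$ exist, are finite, and satisfy
\begin{equation}\label{jump}
G_{f\sigma}(x-i0)-G_{f\sigma}(x+i0)=2\pi if(x)\frac{\mathrm d\sigma}{\mathrm dx}(x).
\end{equation}
For almost every $x$ with respect to the singular part of $\sigma$, we have instead
\begin{equation}\label{Polt}
\lim_{t\downarrow0}|G_\sigma(x\pm it)|=\infty,\qquad
\lim_{t\downarrow0}\frac{G_{f\sigma}(x\pm it)}{G_\sigma(x\pm it)}=f(x).
\end{equation}
The second limit is Poltoratski's theorem \cite{Pol,JL}.

Now let $p,q\in\cP$ be self-adjoint. Left multiplication by $p$ and right
multiplication by $q$ commute on $L^2(M)$. The \emph{left-right distribution} of
$\zeta\in L^2(M)$ is the positive measure $\eta_\zeta$ on $\R^2$ given by
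\[
\int f(x)g(y)\dd\eta_\zeta(x,y)=\tau(f(p)\zeta g(q)\zeta^*).
\]
Its marginals are absolutely continuous with respect to $\mu_p$ and $\mu_q$. The
spectral theorem gives an orthogonal decomposition of $A_p$-$A_q$-bimodules
\[
L^2(M)=H_\ac(p,q)\oplus H_\sing(p,q),
\]
according to whether $\eta_\zeta$ is absolutely continuous or singular with respect
to planar Lebesgue measure. We write $\zeta=\zeta_\ac+\zeta_\sing$.

Under (P), the pairs formed by the left and the right multiplication by $X_j$ are
bi-free with respect to the vector $1$ \cite{BiFree1}. Thus $\eta_1$ is the joint
distribution of a polynomial in the left faces and a polynomial in the right faces
of bi-free, bi-partite pairs, as in \cite[Proposition 3.11]{BBGS}. In general, the
product $(z-p)^{-1}\zeta(w-q)^{-1}$ is, up to sign, the corner entry of the inverse of
$\left[\begin{smallmatrix}z-p&\zeta\\0&w-q\end{smallmatrix}\right]$. This is the
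matrix considered in \cite{BBGS}, except that $\zeta$ is no longer a scalar.

\section{The fibres of a polynomial}\label{sec:fibres}

In this section we fix a primitive polynomial $p$ of degree $d$, and drop it from
the notations $\mu_p,\delta_x^p,G^p_\gamma$. Define
\[
I_x=\{w\in\cP\colon\delta_x(ww^*)=0\}.
\]
By the Cauchy--Schwarz inequality, $w\in I_x$ if and only if $\delta_x(ws)=0$ for
all $s\in\cP$, or equivalently for all $s\in\cS$. Thus $I_x$ is a proper right ideal
of $\cP$ containing $p-x$. Given finitely many bounded Borel functions $f_i$ and
polynomials $w_i$, a computation of the $2$-norm shows that
\begin{equation}\label{fibrewise}
\sum_if_i(p)w_i=0\iff\sum_if_i(x)w_i\in I_x\ \text{ for $\mu$-almost every }x.
\end{equation}

\begin{prop}\label{ideal}
We have $I_x=(p-x)\cP$ for $\mu$-almost every $x$.
\end{prop}

\begin{proof}
We first show that for almost every $x$, all $w\in I_x$ and all $j$,
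\begin{equation}\label{connection}
(\nabla_jp)(x-p)^{-1}w+\nabla_jw=0\quad\text{in }(\cP/I_x)\otimes\cU,
\end{equation}
where the multiplication acts on the second leg.

Let $J$ be an open interval with rational endpoints. Let $\theta_J\in M$ be the
largest projection such that $\theta_Jp''\mathbf 1_J(p)=0$ for each of the finitely
many $p''$. Then $\tau(1-\theta_J)$ is at most $\mu(J)$ times their number. For a
polynomial $f$, and hence by approximation for $f\in C^1(\R)$, formula
\eqref{explicit} gives
\[
T(f(p);a,b)=\sum\iint\frac{f(x)-f(y)}{x-y}\,
\delta_x(p'a)\,\delta_y(bp'')\dd\mu(x)\dd\mu(y),\qquad a,b\in M.
\]
If $b\in M\theta_J$, then $\delta_y(bp'')=0$ almost everywhere on $J$. For such $b$,
and for $f$ compactly supported in $J$, we obtain
\begin{equation}\label{local}
T(f(p);a,b)=\sum\tau\left(af(p)g_{p'',b}(p)p'\right),
\end{equation}
where
\[
g_{p'',b}(x)=\tau\left(p''\mathbf 1_{\R\setminus J}(p)(x-p)^{-1}b\right),\qquad x\in J.
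\]
These functions are continuous on $J$. By Lemma \ref{calculus}(2), formula
\eqref{local} extends to all bounded Borel functions $f$ with compact support in $J$.

Suppose that $w(x)=\sum_if_i(x)w_i\in I_x$ almost everywhere, where the $f_i$ are
such functions. Then $\sum_if_i(p)w_i=0$. Apply $T(\,\cdot\,;a,b)$ with
$b\in M\theta_J$, and use Lemma \ref{calculus}(3) and \eqref{local}. Since $a$ is
arbitrary,
\[
\sum_if_i(p)\left[\sum g_{p'',w_ib}(p)p'+R(w_i,b)\right]=0.
\]
By \eqref{fibrewise}, for almost every $x\in J$ the element $w=w(x)$ satisfies
\begin{equation}\label{inideal}
\sum g_{p'',wb}(x)p'+R(w,b)\in I_x.
\end{equation}
For each $N$, the space $I_x\cap\cP_N$ is the kernel of a Gram matrix that is a Borel
function of $x$. It is therefore spanned by finitely many bounded Borel fields
$w(x)$, which we may cut off to compact subintervals of $J$. It follows that, for
almost every $x$, relation \eqref{inideal} holds for all $J\ni x$, all $w\in I_x$ and
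all $b=s\theta_J$ with $s\in\cS$.

Let $\lambda$ be a linear functional on $\cP$ that vanishes on $I_x$, and put
\[
t=\sum\lambda(p')p''(x-p)^{-1}w+\sum\lambda(w')w''\in\cU.
\]
The operator $\theta_Jt$ is bounded, and \eqref{inideal} gives $\tau(\theta_Jts)=0$
for all $s\in\cS$. So $\theta_Jt=0$. As $\mu$ has no atoms, $\tau(\theta_J)\to1$
when $J$ shrinks to $x$. Hence $t=0$, which proves \eqref{connection}. By Lemma
\ref{kappa}, relation \eqref{connection} also holds with $\partial_j$ in place of
$\nabla_j$.

Choose a nonzero $w_0\in I_x$ of minimal degree $k\ge1$. After rescaling, some word
$cX_j$ of length $k$ has coefficient $1$ in $w_0$. Since $I_x\cap\cP_{k-1}=0$, there is
a functional $\lambda$ that vanishes on $I_x$, equals $1$ at $c$, and vanishes on the
other words of length less than $k$. Then $(\lambda\otimes\id)\partial_jw_0=1$. With
$t_0=-[(\lambda\otimes\id)\partial_jp](x-p)^{-1}$, we have
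\[
t_0w=(\lambda\otimes\id)\partial_jw\in\cP,\qquad w\in I_x.
\]
Taking $w=w_0$ gives $t_0=w_0^{-1}$, and so $I_x=w_0\cP$. In particular $w_0$ is a
nonconstant left factor of $p-x$, which is irreducible for almost every $x$ by (A2).
\end{proof}

The next lemma says that the derivatives of $p$ do not degenerate in the fibres. It
is the reason for excluding polynomials in one variable under (P).

\begin{lemma}\label{generate}
For $\mu$-almost every $x$, the polynomial $p-x$ and the polynomials
\begin{equation}\label{generators}
\left(\id\otimes\delta_x(b\,\cdot)\right)\nabla_jp=\sum p'\delta_x(bp''),
\qquad b\in\cP,\ 1\le j\le n,
\end{equation}
generate $\cP$ as a right ideal. In particular, the polynomials \eqref{generators} do
not all lie in $I_x$.
\end{lemma}

\begin{proof}
Let $\mathcal I$ be the right ideal in question. By Proposition \ref{ideal}, the
common kernel on $\cP_d$ of the functionals $\delta_x(b\,\cdot)$ is
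$I_x^*\cap\cP_d=\C(p-x)$. Hence $\mathcal I$ contains $(\id\otimes\lambda)\nabla_jp$
for every functional $\lambda$ on $\cP_d$ with $\lambda(p-x)=0$. The restriction of
such a $\lambda$ to $\cP_{d-1}$ can be prescribed freely.

Under (F), pick a word $X_jc$ occurring in the leading part of $p$, and let $\lambda$
restrict on $\cP_{d-1}$ to the coefficient of $c$. Then
$(\id\otimes\lambda)\partial_jp$ is a nonzero constant, and we are done.

Under (P), suppose first that the words in the leading part of $p$ do not all begin
with the same letter. Let $X_j$ be one of the initial letters, and let $p_j$ be the
sum of the leading terms beginning with $X_j$. We can choose $\lambda$ to vanish on
$\cP_{d-1}+\C p$, with $\lambda(p_j)=1$. Then $(\id\otimes\lambda)\nabla_jp=-1$.

Suppose finally that all leading words begin with the same letter, say $X_1$. For
$j\ne1$ we have $\nabla_jp\in\cP\otimes\cP_{d-1}$, so
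$\nabla_jp\in\mathcal I\otimes\cP$. Lemma \ref{kappa}, with $W=\cP/\mathcal I$, gives
$\partial_jp\in\mathcal I\otimes\cP$. Write
\[
p=\psi(X_1)+\sum_c\psi_c(X_1)c,
\]
where $c$ runs over the nonempty words that do not begin with $X_1$. If $c=X_j\tilde c$,
then the coefficient of the second leg $\tilde c$ in $\partial_jp$ is $\psi_c(X_1)$ plus
right multiples of polynomials $\psi_e(X_1)$ with $e$ longer than $c$. By downward
induction on the length, every $\psi_c(X_1)$ lies in $\mathcal I$. Hence so does
$\psi(X_1)-x$. Some $\psi_c$ is nonzero because $p$ is admissible, and it is coprime to
$\psi-x$ for all but finitely many $x$. Thus $1\in\mathcal I$.
\end{proof}

For $r=(z-p)^{-1}$, Lemma \ref{calculus}(3) applied to $r(z-p)=1$ gives
\begin{equation}\label{resolvent}
T(r;a,b)=T(p;ar,rb)=\sum\tau(arp')\tau(p''rb),\qquad a,b\in M.
\end{equation}
This is the identity on which \cite{V2000} is based. We use it first to show that the
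marginals of the left-right distributions are absolutely continuous. For sums of free
variables this is due to Belinschi \cite{Bel}, and for polynomials in semicircular
variables to Shlyakhtenko and Skoufranis \cite{SS}; see also \cite{CS}. We include a
proof in the generality that we need.

\begin{lemma}\label{marginal}
The measure $\mu_p$ is absolutely continuous.
\end{lemma}

\begin{proof}
For $a,b\in\cP$, Equation \eqref{resolvent} reads
$G_{\Gamma(b,a)}(z)=\sum G_{p'a}(z)G_{bp''}(z)$. Divide by $G_1(z)^2$ and apply
\eqref{Polt}. At almost every $x$ for the singular part of $\mu$, we get
$\sum\delta_x(p'a)\delta_x(bp'')=0$ for all $a,b,j$. By Lemma \ref{generate}, the set
of such $x$ is $\mu$-null.
\end{proof}

We write $\rho_p$ for the density of $\mu_p$. We end this section by constructing test
elements on which the derivatives of all functions of $p$ vanish. Let
\[
V_p=\{v\in M\colon E_p(wv)=0\text{ for all }w\in\cP_d\}.
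\]
This is a right $A_p$-module. For $v\in V_p$ we have $\tau(vp^kp')=0$ for all $k\ge0$.
Therefore $L(v,f)=0$ when $f$ is a polynomial in $p$, and by continuity when
$f\in A_p$. By Lemma \ref{calculus},
\begin{equation}\label{pass}
T(f;v,b)=0,\qquad T(fm;v,b)=T(m;vf,b)
\end{equation}
for all $v\in V_p$, $f\in A_p$ and $m,b\in M$.

Fix $w_1=1,w_2,\dots,w_\ell$ which, together with $p$, form a basis of $\cP_d$. By
Proposition \ref{ideal}, the Gram matrix $\Delta(x)=[\delta_x(w_i^*w_l)]_{i,l}$ is
invertible almost everywhere. For $K\in\mathbb N$, let $e_K$ be the spectral projection
of $p$ for the set $\{x\colon\|\Delta(x)^{-1}\|\le K\}$. Then $e_K\uparrow1$. For
$s\in M$ put
\begin{equation}\label{GS}
\phi_i^s(x)=\sum_l(\Delta(x)^{-1})_{il}\,\delta_x(w_l^*s),\qquad
s^{[K]}=se_K-\sum_iw_i\phi_i^s(p)e_K.
\end{equation}
By construction $s^{[K]}\in V_p$. The map $s\mapsto s^{[K]}$ is linear and continuous
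for the $2$-norm, and there are constants $c_K$ such that
\begin{equation}\label{GSbound}
\|s-s^{[K]}\|_2\le\|s\|\,\|1-e_K\|_2+c_K\sum_l\|E_p(w_l^*s)\|_2 .
\end{equation}

\section{Left-right distributions and commutants}\label{sec:leftright}

In this section we prove our main result. Fix primitive polynomials $p$ and $q$ and an
element $m\in\cS$. Write $\eta=\eta_m$, and let $\eta_\sing$ be its singular part. By
the spectral theorem, each $\gamma\in L^2(M)$ determines a function
$(x,y)\mapsto\Lambda_{x,y}(\gamma)$ in $L^2(\eta)$ such that
\begin{gather*}
\tau(f(p)mg(q)\gamma)=\int f(x)g(y)\Lambda_{x,y}(\gamma)\dd\eta(x,y),\\
\tau(m_\sing\gamma)=\int\Lambda_{x,y}(\gamma)\dd\eta_\sing(x,y).
\end{gather*}
We choose representatives so that $\Lambda_{x,y}$ is linear on $\cS$. For bounded Borel
functions $f,g$ we have, $\eta$-almost everywhere,
\begin{equation}\label{Lambda}
\Lambda_{x,y}(m^*)=1,\qquad
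\Lambda_{x,y}(g(q)\gamma f(p))=f(x)g(y)\Lambda_{x,y}(\gamma).
\end{equation}

The following proposition is the main analytic step: at singular points,
$\Lambda_{x,y}$ is given by a polynomial. The idea of using \eqref{Polt} to constrain a
singular spectral subspace comes from the work of Jak\v si\'c and Last on Anderson-type
Hamiltonians \cite{JL2}.

\begin{prop}\label{key}
For $\eta_\sing$-almost every $(x,y)$ there exists $a\in\cP$ such that
$\Lambda_{x,y}(s)=\delta_x^p(as)$ for all $s\in\cS$. Moreover,
\begin{equation}\label{resonance}
a\notin(p-x)\cP\quad\text{and}\quad a(q-y)\in(p-x)\cP.
\end{equation}
\end{prop}

\begin{proof}
Disintegrate $\mathrm d\eta(x,y)=\mathrm d\eta^x(y)\dd\mu_p(x)$, where the $\eta^x$ are
finite positive measures, and put
\[
\cG_\gamma(x,w)=\int_\R\frac{\Lambda_{x,y}(\gamma)}{w-y}\dd\eta^x(y),
\qquad w\in\C\setminus\R.
\]
Fix $j$, $b\in\cP$ and $v\in V_p$. Let $r=(w-q)^{-1}$, and let $f$ be a bounded Borel
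function. By \eqref{pass}, Lemma \ref{calculus}(3), and \eqref{resolvent} for $q$,
\begin{align*}
\tau(f(p)mr\Gamma(b,v))&=T(m;vf(p),rb)+T(r;vf(p)m,b)\\
&=\sum\tau(f(p)m'v)\tau(rbm'')+\sum\tau(f(p)mrq'v)\tau(rbq'').
\end{align*}
Since $f$ is arbitrary, for $\mu_p$-almost every $x$ we have
\begin{equation}\label{tworesolvent}
\cG_{\Gamma(b,v)}(x,w)=\sum\delta^p_x(m'v)G^q_{bm''}(w)
+\sum\cG_{q'v}(x,w)G^q_{bq''}(w).
\end{equation}
This holds first for a countable dense set of $w$, and then for all
$w\in\C\setminus\R$ by continuity.

By Lemma \ref{marginal} and \eqref{jump}, there is a Borel set $Y$ with $\mu_q(Y)=1$
such that for $y\in Y$ and $s\in\cS$ we have $\rho_q(y)>0$, the limits $G^q_s(y\pm i0)$
are finite, and
\[
G^q_s(y-i0)-G^q_s(y+i0)=2\pi i\rho_q(y)\delta^q_y(s).
\]
The measure $\eta_\sing$ is the restriction of $\eta$ to a Borel set
$\Sigma\subseteq\R\times Y$ of planar Lebesgue measure zero. As $\mu_p$ is absolutely
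continuous, the section $\Sigma_x$ is Lebesgue-null for $\mu_p$-almost every $x$. For
such $x$, the limits \eqref{Polt} with $\sigma=\eta^x$ hold $\eta^x$-almost everywhere on
$\Sigma_x$. Divide \eqref{tworesolvent} by $G_{\eta^x}(w)$, take $w=y\pm it$, and let
$t\downarrow0$. The first sum on the right stays bounded before the division, so it
disappears. We obtain, for both signs and $\eta_\sing$-almost every $(x,y)$,
\[
\Lambda_{x,y}(\Gamma(b,v))=\sum\Lambda_{x,y}(q'v)\,G^q_{bq''}(y\pm i0).
\]
Subtracting one of these equalities from the other eliminates the conjugate variable:
\begin{equation}\label{vanish}
\sum\Lambda_{x,y}(q'v)\,\delta_y^q(bq'')=0.
\end{equation}

At $\eta_\sing$-almost every point, \eqref{vanish} holds simultaneously for all $j$,
all $b\in\cP$, and all $v=s^{[K]}$ with $K\in\mathbb N$ and $s$ in a basis of $\cS$.
Fix such a point, take $K\ge\|\Delta(x)^{-1}\|$, and put $c=\sum q'\delta_y^q(bq'')$. By
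\eqref{GS} and \eqref{Lambda}, Equation \eqref{vanish} becomes
\[
\Lambda_{x,y}(cs)=\sum_i\Lambda_{x,y}(cw_i)\phi_i^s(x)=\delta_x^p(a_cs),\qquad s\in\cS,
\]
where $a_c=\sum_{i,l}\Lambda_{x,y}(cw_i)(\Delta(x)^{-1})_{il}w_l^*\in\cP$.

The set of all $c\in\cP$ for which $\Lambda_{x,y}(c\,\cdot)=\delta^p_x(a\,\cdot)$ on
$\cS$ for some $a\in\cP$ is a right ideal. It contains the elements just considered,
and it contains $q-y$ by \eqref{Lambda}. By Lemma \ref{generate} for $q$, it contains
$1$. This proves the first assertion. Finally, \eqref{Lambda} gives
$\delta^p_x(am^*)=1$ and $\delta^p_x(a(q-y)s)=0$ for all $s\in\cS$. So
\eqref{resonance} follows from Proposition \ref{ideal}.
\end{proof}

It remains to understand the algebraic condition \eqref{resonance}. Call
$(x,y)\in\R^2$ \emph{resonant} if $p-x$ and $q-y$ are irreducible, both have nonzero
constant terms, and \eqref{resonance} holds for some $a\in\cP$. We write $p\sim q$ if
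\begin{equation}\label{equivalent}
pa=a(\alpha q+\beta)\quad\text{for some }0\ne a\in\cP\text{ and }
\alpha,\beta\in\R,\ \alpha\ne0.
\end{equation}
The next lemma uses standard arguments from Cohn's factorization theory \cite{Cohn};
compare also the proof of \cite[Theorem 4.3]{Vol}.

\begin{lemma}\label{algebra}
\begin{enumerate}
\item If there are infinitely many resonant points, then $p\sim q$.
\item If $p=q$, then all but finitely many resonant points lie on the diagonal. At a
resonant point $(x,x)$, every $a$ satisfying \eqref{resonance} belongs to
$\C+(p-x)\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $p$ and $q$ have no constant terms. Let $(x,y)$ be resonant, put
$f=p-x$ and $g=q-y$, and write $ag=fb$. By (A4), the right ideal $a\cP+f\cP$ is generated
by a left factor of $f$. Since $f$ is irreducible and $a\notin f\cP$, we get
$a\cP+f\cP=\cP$. We have $b\notin\cP g$, since otherwise $a\in f\cP$. In the same way,
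then, $\cP g+\cP b=\cP$. Choose polynomials with $au+fv=1$ and $u_1g+v_1b=1$. The matrix
$S=\left[\begin{smallmatrix}a&f\\u_1&-v_1\end{smallmatrix}\right]$ satisfies
\[
S\begin{bmatrix}u&g\\v&-b\end{bmatrix}=\begin{bmatrix}1&0\\ \star&1\end{bmatrix},\qquad
S\begin{bmatrix}0&g\\1&-b\end{bmatrix}=\begin{bmatrix}f&0\\-v_1&1\end{bmatrix}.
\]
Evaluate at tuples $Z$ of a fixed size. By the first equality, $\det S(Z)$ is a
polynomial without zeros, hence a constant. By the second, $\det f(Z)$ is a constant
multiple of $\det g(Z)$. Normalizing at $Z=0$, we see that $(1/x,1/y)$ belongs to the
algebraic set
\[
\Omega=\{(s,t)\in\C^2\colon\det(1-sp(Z))=\det(1-tq(Z))\text{ for all }Z\}.
\]

By (A5), for every large $N$ there is a $Z$ for which the two determinants have degree
exactly $N$, in $s$ and in $t$ respectively. Thus $\Omega\ne\C^2$, and neither coordinate
is constant on any irreducible curve $\Omega_0\subseteq\Omega$. In the function field of
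such a curve, let $\mathbb K$ be the subfield generated over $\C$ by all the
determinants. The degree $[\C(s):\mathbb K]$ divides every large $N$, so
$\mathbb K=\C(s)$. Likewise $\mathbb K=\C(t)$. Now $t\in\C(s)$ is integral over $\C[s]$,
so $t\in\C[s]$, and symmetrically $s\in\C[t]$. Hence $\Omega_0$ is a line
$t=\alpha s+t_0$ with $\alpha\ne0$.

Taking $s=0$ gives $\det(1-t_0q(Z))=1$ for all $Z$. By (A5), applied to the leading part
of $q$, this forces $t_0=0$. So $p(Z)$ and $\alpha q(Z)$ always have the same
characteristic polynomial. Choosing a Hermitian tuple with $q(Z)\ne0$ shows that $\alpha$
is real, and (A3) gives $p\sim q$. If $p=q$, then $\alpha^N=1$ for every large $N$, so
$\alpha=1$. Since $\Omega$ is a finite union of points and irreducible curves, this
proves (1) and the first statement of (2).

For the last statement, consider the algebra
$\mathcal E=\{a\in\cP\colon af\in f\cP\}/f\cP$, which acts on $\cP/f\cP$ by left
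multiplication. We saw that its nonzero elements act surjectively, so it has no zero
divisors. If $af=fb$ and $\deg a\ge\deg f$, then the leading part of $a$ is a right
multiple of that of $f$, so the degree of $a$ can be lowered modulo $f\cP$. Thus
$\mathcal E$ is finite dimensional, and $\mathcal E=\C$.
\end{proof}

We can now describe $L^2(M)$ as a bimodule over any two polynomials.

\begin{theorem}\label{Main}
Assume {\rm(F)} or {\rm(P)}, and let $p$ and $q$ be primitive polynomials.
\begin{enumerate}
\item If $p\not\sim q$, then $H_\sing(p,q)=0$.
\item If $p\sim q$, and $a=u|a|$ is the polar decomposition of a polynomial as in
\eqref{equivalent}, then $u$ is unitary, $u^*pu=\alpha q+\beta$, and
\[
H_\sing(p,q)=L^2(A_p)u.
\]
In particular, $H_\sing(p,p)=L^2(A_p)$.
\item In both cases, the $A_p$-$A_q$-bimodule $H_\ac(p,q)$ is isomorphic to
$(L^2(A_p)\otimes L^2(A_q))^{\oplus\infty}$.
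\end{enumerate}
\end{theorem}

\begin{proof}
The vectors $m_\sing$ with $m\in\cS$ are dense in $H_\sing(p,q)$. The marginals of
$\eta=\eta_m$ have no atoms. By Proposition \ref{key} and (A2), $\eta_\sing$-almost every
point is therefore resonant. Finite sets are $\eta$-null, so (1) follows from Lemma
\ref{algebra}(1).

Suppose that $p=q$. Proposition \ref{key} and Lemma \ref{algebra}(2) show that, for
$s\in\cS$ and $\eta_\sing$-almost every $(x,y)$,
\[
\Lambda_{x,y}(s)=\Lambda_{x,y}(1)\delta^p_x(s)=\Lambda_{x,y}(E_p(s)).
\]
Integrating, we get $\tau(m_\sing(s-E_p(s)))=0$. Hence $m_\sing\in L^2(A_p)$.
Conversely, the left-right distributions of vectors in $L^2(A_p)$ live on the diagonal.
So $H_\sing(p,p)=L^2(A_p)$.

In the general case of (2), put $\tilde q=\alpha q+\beta$. The polynomial $a$ is
invertible in $\cU$, so $u$ is unitary. From $a^*a\tilde q=a^*pa=\tilde qa^*a$ we see that
$|a|$ commutes with $\tilde q$, and thus $pu=u\tilde q$. The map $\zeta\mapsto\zeta u$ then
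carries $H_\sing(p,p)$ onto $H_\sing(p,q)$.

We turn to (3). An absolutely continuous left-right distribution is concentrated on
$\{\rho_p>0\}\times\{\rho_q>0\}$, so it is absolutely continuous with respect to
$\mu_p\otimes\mu_q$. Therefore $H_\ac(p,q)$ is a direct integral of separable Hilbert
spaces $H_{x,y}$ over $\mu_p\otimes\mu_q$. We must show that almost all of them have
infinite dimension.

Let $m\in\cP$, $v\in V_p$ and $b\in V_q^*$, and take $j=1$. By \eqref{pass} and its
adjoint version (Lemma \ref{calculus}(4)),
\[
\tau(f(p)mg(q)\Gamma(b,v))=T(m;vf(p),g(q)b).
\]
So the inner product in $H_{x,y}$ of the components of $m$ and of $\Gamma(b,v)^*$ is
\begin{equation}\label{pairing}
\sum\delta_x^p(m'v)\,\delta_y^q(bm'').
\end{equation}
Let $v$ and $b^*$ run over the elements \eqref{GS} for $p$ and $q$ respectively, with
$s$ in a basis of $\cS$. By \eqref{GS} and Proposition \ref{ideal}, the common kernels in
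$\cP$ of the functionals $\delta^p_x(\cdot\,v)$, and of the functionals
$\delta_y^q(b\,\cdot)$, are almost everywhere
\[
W_x=\cP_{\deg p}+(p-x)\cP\quad\text{and}\quad\widetilde W_y=\cP_{\deg q}+\cP(q-y).
\]
In view of \eqref{pairing}, it suffices to find polynomials $m_k$, $k\ge1$, such that
the $\nabla_1m_k$ are linearly independent in $(\cP/W_x)\otimes(\cP/\widetilde W_y)$.

Choose a word $c$ of length $\deg p$ that is not proportional to the leading part of
$p$, and similarly a word $\tilde c$ for $q$. The leading part of an element of $W_x$ of
degree greater than $\deg p$ is a right multiple of the leading part of $p$. Hence the
words $cX_2X_1^i$, $i\ge0$, are linearly independent modulo $W_x$. Likewise the words
$X_1^iX_2\tilde c$ are linearly independent modulo $\widetilde W_y$. For
$m_k=cX_2X_1^kX_2\tilde c$, the image of $\nabla_1m_k$ equals that of
$cX_2(\nabla_1X_1^k)X_2\tilde c$. These images are linearly independent, because the
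$\nabla_1X_1^k$ are linearly independent in $\C[X_1]\otimes\C[X_1]$.
\end{proof}

The first consequence is the analogue of Bergman's theorem.

\begin{corollary}\label{commutant}
Let $P=\varphi(p)$ be admissible, with $p$ primitive. Then
\[
\{P\}'\cap M=A_p.
\]
The algebra $A_p$ is a singular maximal abelian subalgebra of $M$ with Puk\'anszky
invariant $\{\infty\}$. It is also mixing: if $a,b\in M$ with $E_p(b)=0$, and $(f_k)$ is a
bounded, weakly null sequence in $A_p$, then
\begin{equation}\label{mixing}
\|E_p(af_kb)\|_2\to0.
\end{equation}
\end{corollary}

\begin{proof}
Take $q=p$. If $\zeta\in M$ commutes with $P$, then $\eta_\zeta$ lives on the
Lebesgue-null set $\{\varphi(x)=\varphi(y)\}$. If $\zeta$ is a unitary normalizing $A_p$,
then $\eta_\zeta$ lives on the graph of a Borel function. In both cases
$\zeta\in H_\sing(p,p)\cap M=A_p$. The Puk\'anszky invariant is the multiplicity found in
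Theorem \ref{Main}(3).

For \eqref{mixing}, note that $b\in H_\ac(p,p)$. So there is $F\in L^1(\mu_p\otimes\mu_p)$
with
\[
\tau(f(p)bg(p)a)=\iint f(x)g(y)F(x,y)\dd\mu_p(x)\dd\mu_p(y)
\]
for all bounded Borel $f,g$. Viewing $f_k$ as a function, we get
$\delta^p_y(af_kb)=\int f_k(x)F(x,y)\dd\mu_p(x)$. This is uniformly bounded and tends to
zero for almost every $y$.
\end{proof}

\begin{corollary}\label{conjugacy}
For admissible polynomials $P$ and $Q$, the following are equivalent:
\begin{enumerate}
\item $P\zeta=\zeta Q$ for some nonzero $\zeta\in L^2(M)$;
\item $P$ and $Q$ are unitarily equivalent in $M$;
\item $Pa=aQ$ for some nonzero $a\in\cP$;
\item $P(Z)$ and $Q(Z)$ have the same eigenvalues for every tuple of matrices $Z$.
\end{enumerate}
\end{corollary}

\begin{proof}
The equivalence of (3) and (4) is (A3). The polar decomposition gives
(3)$\Rightarrow$(2), as above, and (2)$\Rightarrow$(1) is trivial. Assume (1), and write
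$P=\varphi(p)$ and $Q=\psi(q)$ with $p,q$ primitive. Then $\eta_\zeta$ lives on the null
set $\{\varphi(x)=\psi(y)\}$. By Theorem \ref{Main}, relation \eqref{equivalent} holds
and $\eta_\zeta$ lives on the line $x=\alpha y+\beta$. As $\eta_\zeta$ has no atoms,
$\varphi(\alpha y+\beta)=\psi(y)$ for infinitely many $y$, hence for all $y$. Thus
$Pa=a\varphi(\alpha q+\beta)=aQ$.
\end{proof}

Note that conditions (3) and (4) do not involve the distribution of $X_1,\dots,X_n$. We
return next to the distribution $\eta_1$ of Section \ref{at}, which under (P) is a
bi-free joint distribution.

\begin{corollary}\label{bifree}
Let $p,q$ be primitive, and let $\eta_1$ be the probability measure on $\R^2$ with Cauchy
transform $\tau((z-p)^{-1}(w-q)^{-1})$. If $p\not\sim q$, then $\eta_1$ is absolutely
continuous. If $p\sim q$, then, with the notation of Theorem {\rm\ref{Main}}, the singular
part of $\eta_1$ is the image of $|\delta_x^p(u)|^2\dd\mu_p(x)$ under the map
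$x\mapsto(x,(x-\beta)/\alpha)$.
\end{corollary}

\begin{proof}
The projection of $1$ onto $H_\sing(p,q)$ is $0$ in the first case and $E_p(u^*)u$ in the
second.
\end{proof}

\begin{ex}
The leading part of a composite polynomial is proportional to a proper power. Hence
$X_1+tX_2$ (for real $t\ne0$), $X_1X_2+X_2X_1$, $i[X_1,X_2]$, $X_1^2+X_2^2$ and
$X_1X_2X_1$ are primitive, and each generates a maximal abelian subalgebra. Evaluation at
scalars shows that no two of them are related by $\sim$, so these subalgebras are
mutually coarse. On the other hand, if $c=X_1+iX_2$, then $p=cc^*$ and $q=c^*c$ are
distinct primitive polynomials with $pc=cq$. The radial subalgebra of $L(\mathbb F_n)$ is
the case $M_j=W^*(g_j)$, $X_j=g_j+g_j^{-1}$, $p=X_1+\cdots+X_n$ of (P).
\end{ex}

\section{Maximal amenability}\label{sec:absorb}

The bimodule structure alone does not imply maximal amenability, since the hyperfinite
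factor also has maximal abelian subalgebras with coarse complement. As in Popa's argument
\cite{Popa}, we study sequences that asymptotically commute with a subalgebra. Such a
sequence makes $\nabla$ inner on that subalgebra, in a weak sense. The bilinear form which
implements $\nabla$ plays a role similar to that of the central states of Boutonnet and
Carderi \cite{BoC}.

Fix a primitive polynomial $p$, an index $j$ and a free ultrafilter $\omega$ on
$\mathbb N$. To a weakly null sequence $(u_k)$ of unitaries in $M$ we associate
\[
C(a,b)=\lim_{k\to\omega}T(u_k;a,u_k^*b),\qquad
\|a\|_C=\sup_{\|b\|\le1}|C(a,b)|,\qquad a,b\in M.
\]
By Lemma \ref{calculus}(2), we have $\|a\|_C\le c_0\|a\|_2$.

\begin{lemma}\label{inner}
If $m\in M$ and $\|[u_k,m]\|_2\to0$, then
\[
T(m;a,b)=C(a,mb)-C(am,b),\qquad a,b\in M.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{calculus}(3),
\begin{align*}
T(mu_k;a,u_k^*b)&=T(m;a,b)+T(u_k;am,u_k^*b),\\
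T(u_km;a,u_k^*b)&=T(u_k;a,mu_k^*b)+T(m;au_k,u_k^*b).
\end{align*}
By Lemma \ref{calculus}(2), the two left sides have the same limit, and $mu_k^*b$ may be
replaced by $u_k^*mb$ in the limit. The last term tends to zero by Lemma
\ref{calculus}(5).
\end{proof}

\begin{lemma}\label{support}
Suppose that $\|[u_k,h]\|_2\to0$ for some Haar unitary $h\in A_p$. If $(a_k)$ is a bounded
sequence in $M$ such that $\|E_p(wa_k)\|_2\to0$ for all $w\in\cP$, then $\|a_k\|_C\to0$.
\end{lemma}

\begin{proof}
By \eqref{GSbound}, it is enough to prove that $C(s^{[K]},b)=0$ for all $s,b\in M$ and all
$K$. By continuity in the $2$-norm we may assume that $s\in\cS$. Then $v=s^{[K]}\in V_p$ is
a finite sum $\sum_rs_rf_r$ with $s_r\in\cS$ and $f_r\in A_p$.

By \eqref{pass} and Lemma \ref{inner}, $C(v,b)=C(vh^i,h^{-i}b)$ for every
$i\in\mathbb Z$. That is,
\[
C(v,b)=\lim_{k\to\omega}\tau(u_k\gamma_{i,k}),\quad\text{where}\quad
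\gamma_{i,k}=\Gamma(u_k^*h^{-i}b,vh^i).
\]
We claim that the vectors $\gamma_{i,k}$ and $\gamma_{l,k}$ are almost orthogonal when
$|i-l|$ is large, uniformly in $k$. Since
$\gamma_{l,k}^*=\pm\Gamma(h^{-l}v^*,b^*h^lu_k)$, Lemma \ref{Bochner} and Lemma
\ref{calculus}(4) bound $|\tau(\gamma_{i,k}\gamma_{l,k}^*)|$ by a constant independent of
$i,l,k$, multiplied by
\begin{align*}
&|T(\xi;b^*h^{l-i}b,vh^{i-l}v^*)|+\|L(vh^i,h^{-l}v^*)\|_2+\|L(vh^l,h^{-i}v^*)\|_2\\
&\qquad+|\tau(b^*h^{l-i}b)|+|\tau(vh^{i-l}v^*)|.
\end{align*}
This expression does not involve $k$. By \eqref{pass},
\[
L(vh^i,h^{-l}v^*)=\sum_rL(vh^{i-l}f_r^*,s_r^*).
\]
The powers of $h$ tend weakly to zero. As $s_r^*\in\cS$, formula \eqref{explicit} shows that
the last sum tends to zero in norm when $|i-l|\to\infty$. The term containing $\xi$ tends to
zero by Lemma \ref{calculus}(5), and the two traces clearly do. Thus
$|\tau(\gamma_{i,k}\gamma_{l,k}^*)|\le\vartheta(i-l)$ for some sequence
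$\vartheta\colon\mathbb Z\to[0,\infty)$ vanishing at infinity. Averaging over $i$, we obtain
\[
|C(v,b)|^2\le\sup_k\Big\|\frac1N\sum_{i=1}^N\gamma_{i,k}\Big\|_2^2
\le\frac1{N^2}\sum_{i,l=1}^N\vartheta(i-l),
\]
and the right side tends to zero as $N\to\infty$.
\end{proof}

\begin{theorem}\label{Absorb}
Assume {\rm(F)} or {\rm(P)}. Let $p$ be a primitive polynomial, and let $B\subseteq M$ be a
unital von Neumann subalgebra such that $B\cap A_p$ is diffuse. Suppose that $B$ is amenable
or, more generally, that there is a weakly null sequence of unitaries $u_k\in M$ with
$\|[u_k,m]\|_2\to0$ for all $m\in B$. Then $B\subseteq A_p$. In particular, $A_p$ is maximal
amenable in $M$.
\end{theorem}

\begin{proof}
The algebra $B$ is diffuse. If it is amenable, then by Connes' theorem \cite{Con} it is the
direct sum of a type I algebra with diffuse center and the tensor product of the hyperfinite
II$_1$ factor with an abelian algebra. It then contains a sequence $(u_k)$ as in the
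statement. So we assume that such a sequence is given.

Choose a Haar unitary $h\in B\cap A_p$, and suppose that some unitary $u\in B$ is not in
$A_p$. Put $g=E_p(u^*)$. Then $\|g\|_2<1$, so the projection
$e=\mathbf 1_{[0,1)}(|g|)\in A_p$ is nonzero. Note that $e$ does not depend on $j$. Fix $j$,
and let $C$ be the form associated to $(u_k)$.

We first show that for every bounded, weakly null sequence $(f_k)$ in $A_p$,
\begin{equation}\label{decay}
\|af_k\|_C\to0,\qquad a\in Me.
\end{equation}
For any $a\in M$, Lemma \ref{inner} gives
\[
C(af_ku^*,ub)-C(af_k,b)=T(u;af_ku^*,b).
\]
By Lemma \ref{calculus}(5), it follows that $\|af_ku^*\|_C-\|af_k\|_C\to0$. By
\eqref{mixing} and Lemma \ref{support}, we also have $\|af_k(u^*-g)\|_C\to0$. Hence
$\limsup_k\|af_k\|_C=\limsup_k\|agf_k\|_C$. Iterating, we get
\[
\limsup_k\|af_k\|_C\le c_0\|ag^N\|_2\sup_k\|f_k\|,\qquad N\ge1.
\]
If $a\in Me$, then $\|ag^N\|_2\to0$. This proves \eqref{decay}.

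Let $\widetilde C$ be the form associated to the sequence $(h^k)$. Since $h^k\in B$, Lemma
\ref{inner} gives
\[
T(h^k;a,h^{-k}b)=C(a,b)-C(ah^k,h^{-k}b).
\]
By \eqref{decay}, $\widetilde C=C$ on $Me\times M$. The sequence $(h^k)$ commutes with all of
$A_p$, so Lemma \ref{inner} applies to $\widetilde C$ with $m=\exp(itp)$. As $Me$ is a right
$A_p$-module, for $a\in Me$ and $b\in M$ we obtain
\[
F(t):=T(\exp(itp);a,\exp(-itp)b)=C(a,b)-C(a\exp(itp),\exp(-itp)b).
\]
By Lemma \ref{marginal} and the Riemann--Lebesgue lemma, $\exp(itp)\to0$ weakly as
$|t|\to\infty$. Thus, by \eqref{decay}, $F$ has the same limit at $+\infty$ and at $-\infty$.

We now compute the difference of these two limits directly. Lemma \ref{calculus}(3) gives
\[
F'(t)=iT(p;a\exp(itp),\exp(-itp)b).
\]
Let $S$ be a Borel set on which $\rho_p$ is bounded and such that $\mathbf 1_S(p)\le e$. Take
$a=a_0\mathbf 1_S(p)$ and $b=\mathbf 1_S(p)b_0$, with $a_0,b_0\in\cP$. Then
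\[
F'(t)=i\sum\int_S\exp(itx)\,\delta^p_x(p'a_0)\rho_p(x)\dd x
\int_S\exp(-ity)\,\delta^p_y(b_0p'')\rho_p(y)\dd y.
\]
By Plancherel's theorem,
\[
0=\int_\R F'(t)\dd t
=2\pi i\int_S\sum\delta^p_x(p'a_0)\,\delta^p_x(b_0p'')\,\rho_p(x)^2\dd x.
\]
Since $S,a_0,b_0$ and $j$ are arbitrary, all the polynomials \eqref{generators} lie in $I_x$
for $x$ in a set of $\mu_p$-measure $\tau(e)>0$. This contradicts Lemma \ref{generate}.
\end{proof}

We deduce an alternative of Tits type for polynomials.

\begin{corollary}
Let $P$ be admissible, and let $Q\in\cP$ be self-adjoint. Then either $PQ=QP$, or
$W^*(P,Q)$ has no nonzero amenable direct summand.
\end{corollary}

\begin{proof}
Write $P=\varphi(p)$ with $p$ primitive. Let $e\ne0$ be a central projection of $W^*(P,Q)$
such that $W^*(P,Q)e$ is amenable. By Corollary \ref{commutant}, $e\in A_p$. The algebra
$W^*(P,Q)e\oplus A_p(1-e)$ is amenable and contains the diffuse algebra $W^*(P)$. By Theorem
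\ref{Absorb}, it is contained in $A_p$. Hence $[P,Q]e=0$. Since nonzero polynomials have
trivial kernel, $[P,Q]=0$.
\end{proof}

\begin{remark}
We conclude with the limits of these results. Under (P), polynomials in one variable must be
excluded, because the commutant of $X_1$ contains $\{X_1\}'\cap M_1$. Some restriction on
atoms is needed as well, since two free projections generate a noncommutative amenable
algebra. Finally, Theorem \ref{Main} classifies the algebras $A_p$ up to unitary conjugacy.
It makes no claim about conjugacy by arbitrary automorphisms of $M$.
\end{remark}

\end{document}
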